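# Zero-measure spectrum for multi-frequency codings, and Simon's subshift conjecture at low complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Damanik and Lenz obtained zero-measure spectrum by combining a two-block estimate for solutions with Kotani's theorem. We prove a similar estimate for two different blocks. We deduce that every nonconstant semialgebraic step potential over every minimal translation or skew-shift of a torus, in any dimension, has zero-measure spectrum. More generally, Simon's subshift conjecture holds for every strictly ergodic subshift whose complexity satisfies $\sum n^{-2}\log p(n)<\infty$. Without unique ergodicity it holds whenever $\liminf p(n)/n<\infty$, and for Schrödinger operators this threshold is sharp.

## 1. The problem and the results

Let $A$ be a finite set and $\Omega\subset A^{\mathbb Z}$ a subshift, with shift $T$. Let $L_n$ be the set of words of length $n$ occurring in $\Omega$, and let $p(n)=\#L_n$. We treat two settings together.

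* **Schrödinger:** $A\subset\mathbb R$, and $(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+\omega_n\psi(n)$ on $\ell^2(\mathbb Z)$.
* **CMV:** $A$ lies in the open unit disc, and $H_\omega$ is the extended CMV matrix with Verblunsky coefficients $\omega_n$.

Put $\Sigma=\bigcup_{\omega\in\Omega}\sigma(H_\omega)$. Lebesgue measure is written $|\cdot|$, and $\gamma_\mu$ is the Lyapunov exponent of an invariant probability measure $\mu$.

Simon [S, §12.8] conjectured, in the CMV setting, that $|\Sigma|=0$ for every aperiodic minimal subshift. Avila, Damanik and Zhang [ADZ] constructed counterexamples in both settings. This left open which hypotheses make the conjecture true. In particular, it remained open for codings of multi-frequency rotations, skew-shifts and general interval exchanges.

### Best previous results

This account is from memory, without a literature search.

* Zero measure holds for Sturmian potentials [BIST] and primitive substitutions [L, LTWW].
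* The main general theorem, due to Damanik and Lenz [DL1, DL3], assumes Boshernitzan's condition (B). This condition forces both unique ergodicity and $\liminf p(n)/n<\infty$. It covers almost all, but not all, codings of circle rotations, interval exchanges and Arnoux–Rauzy subshifts [DL2].
* Some special families beyond (B) are known, notably simple Toeplitz subshifts [LQ, GLNS].
* Chaika, Damanik, Fillman and Gohlke [CDFG] treated **almost every translation of $\mathbb T^2$**. Using special codings that satisfy (B), they showed that every continuous sampling function is a uniform limit of finitely valued ones with zero-measure spectrum. For higher dimensions they gave a conditional scheme.
* Under polynomial complexity and transitivity assumptions, [ADZ] proved the weaker conclusion that the density of states is singular.

### New results

Theorems A, B and C hold in both settings.

**Theorem A.** Suppose that
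$$\sum_{n\ge1}\frac{\log p(n)}{n^2}<\infty. \tag{1}$$
Let $Z=\{x:\gamma_\mu(x)=0\text{ for some ergodic }\mu\text{ on }\Omega\}$. Then $\Sigma\setminus Z$ has Hausdorff dimension zero. If moreover $\Omega$ has no periodic point and at most countably many ergodic measures, then $|\Sigma|=0$.

Condition (1) allows $p(n)$ to be as large as $\exp(n/\log^2n)$. Theorem A settles the multi-frequency problem in every dimension, with no arithmetic condition.

**Theorem B.** Let $S\theta=\Lambda\theta+\alpha$ be a minimal map of $\mathbb T^d$, where $\Lambda$ is a unipotent integer matrix. Let $f:\mathbb T^d\to A$ have semialgebraic level sets in $[0,1)^d$, and suppose $f$ is not almost everywhere constant. Then for every $\theta$, the operator with coefficients $f(S^n\theta)$ has spectrum of measure zero.

Taking $\Lambda=I$ and step functions on boxes extends the approximation theorem of [CDFG] to **every $d$ and every minimal translation**. Taking skew-shifts covers the potentials $\lambda\chi_{[0,\beta)}(Q(n)\bmod1)$, for all $\lambda\ne0$, all $0<\beta<1$, and all nonconstant real polynomials $Q$ with irrational leading coefficient.

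A finite set $W$ of words occurring in $\Omega$ *tiles* $\Omega$ if every $\omega\in\Omega$ is a concatenation of words from $W$. We say $\Omega$ has *finite rank* if it has tiling sets of bounded cardinality whose shortest words are arbitrarily long.

**Theorem C.** If $\Omega$ has finite rank and no periodic point, then $|\Sigma|=0$. In particular, $|\Sigma|=0$ for every aperiodic minimal subshift with $\liminf p(n)/n<\infty$.

This contains the zero-measure theorem under (B). It also covers all Arnoux–Rauzy subshifts and all aperiodic codings of minimal interval exchanges by half-open intervals, uniquely ergodic or not, since these have $p(n)=O(n)$.

**Theorem D.** Let $a\ne b$ be real and let $\varphi(n)\to\infty$. There is an aperiodic minimal subshift over $\{a,b\}$, with $p(n)\le n\varphi(n)$ for all large $n$, whose Schrödinger spectrum has positive measure.

Thus the complexity threshold in Theorem C is sharp, and the countability assumption in Theorem A cannot be dropped.

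### The idea and its sources

The source paper [DL0] applies the Cayley–Hamilton identity to a repeated block $ww$, relating the values of a solution at the three block endpoints. With a trace bound, this is incompatible with a positive Lyapunov exponent. Hence $\Sigma\subset\{\gamma=0\}$, and Kotani's theorem gives $|\Sigma|=0$.

We follow this reduction to Kotani's theorem. Our estimate resembles that of [DL0] but applies to arbitrary adjacent blocks $vw$, so neither repetitions nor trace bounds are needed. The price is possible cancellation between the two transfer matrices, and we show that this affects few energies. The systems of Theorem B with $d\ge2$ are not considered in [DL0]. The case $d=1$ answers its first open problem as a by-product.

The quantity we use to measure cancellation appears in the avalanche principle of Goldstein and Schlag [GS]. Excluding parameters scale by scale goes back, for cocycles, at least to Young [Y]. Condition (1) is of the type in the de Bruijn–Erdős lemma on nearly subadditive sequences. Theorem D modifies the construction of [ADZ], and its new feature is the complexity bound.

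## 2. Notation and two quoted facts

The spectral parameter $x$ ranges over $J=[\min A-2,\max A+2]$ in the Schrödinger setting, and over the unit circle $J$ in the CMV setting. Arcs will also be called intervals. The respective transfer matrices are
$$M_a(x)=\begin{pmatrix}x-a&-1\\1&0\end{pmatrix},\qquad M_a(x)=\frac1{\sqrt{1-|a|^2}}\begin{pmatrix}x&-\bar a\\-ax&1\end{pmatrix}.$$
For $w=w_1\cdots w_n$ put $M_w=M_{w_n}\cdots M_{w_1}$. Since $|\det M_w|=1$, we have $\|M_w^{-1}\|=\|M_w\|\ge1$.

Let $\kappa=\max_{a\in A,\,x\in J}\log\|M_a(x)\|$. Adding or deleting a letter at either end of $w$ changes $\log\|M_w\|$ by at most $\kappa$. Define
$$g_n(\omega,x)=\log\|M_{\omega_1\cdots\omega_n}(x)\|,\qquad \gamma_\mu(x)=\lim_n\frac1n\int g_n\,d\mu=\inf_n\frac1n\int g_n\,d\mu .$$
By bounded convergence, $\gamma_\mu(x)$ is the average of $\gamma_\nu(x)$ over the ergodic components $\nu$ of $\mu$.

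**(F1) Bounded solutions** (Johnson [J]; see [DFLY] for CMV). If $x\in\Sigma$, there are $\omega\in\Omega$ and a bounded sequence $U:\mathbb Z\to\mathbb C^2\setminus\{0\}$ with $U(n)=M_{\omega_n}(x)U(n-1)$ for all $n$.

**(F2) Kotani's theorem** ([K]; see [S, §10.11] for CMV). If $\mu$ is an ergodic measure on $A^{\mathbb Z}$ not supported on a periodic orbit, then $\gamma_\mu(x)>0$ for almost every $x\in J$.

We measure the cancellation between two blocks by
$$R(v,w;x)=\frac{\|M_v(x)\|\,\|M_w(x)\|}{\|M_{vw}(x)\|}\ge1.$$

## 3. Three lemmas

**Lemma 1 (two-block estimate).** Let $W$ tile $\Omega$ and let $x\in\Sigma$. There are $v,w\in W$, with $vw$ occurring in $\Omega$, such that
$$\min\bigl(\|M_v(x)\|,\|M_w(x)\|\bigr)\le4R(v,w;x).$$

*Proof.* We first show that for all words $v,w$ and all $u\in\mathbb C^2$,
$$\|M_{vw}\|\,\|u\|\le\|M_v\|\,\|M_wu\|+\|M_w\|\,\|M_v^{-1}u\|. \tag{2}$$
This resembles the identity $(\operatorname{tr}M)u=Mu+M^{-1}u$ used in [DL0].

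Assume $\|u\|=1$ and complete $u$ to an orthonormal basis $u,u'$. For a unit vector $y$, write $M_vy=\beta u+\beta'u'$. Then $|\beta|\le\|M_v\|$ and
$$|\beta'|=|\det(u,M_vy)|=|\det(M_v^{-1}u,y)|\le\|M_v^{-1}u\|.$$
Applying $M_w$ gives (2).

Now take $\omega$ and $U$ from (F1). Cut $\omega$ into words of $W$ occupying intervals $(n_j,n_{j+1}]$. Choose $j$ with $\|U(n_j)\|\ge\frac12\sup_i\|U(n_i)\|$, and let $v,w$ be the blocks before and after this cut. For $u=U(n_j)$ we have $M_wu=U(n_{j+1})$ and $M_v^{-1}u=U(n_{j-1})$. So (2) gives
$$\|M_{vw}\|\le2(\|M_v\|+\|M_w\|)\le4\max(\|M_v\|,\|M_w\|),$$
which is the claim. ∎

**Lemma 2 (cancellation is rare).** There is $C=C(A)$ such that, for all nonempty words $v,w$ and all $t\ge1$, the set $\{x\in J:R(v,w;x)>t\}$ is covered by at most $C|vw|$ intervals of total length at most $C/t$. Consequently
$$\int_J\log R(v,w;x)\,dx\le C. \tag{3}$$

*Proof.* Inequality (3) follows by integrating the measure bound against $dt/t$ on $[1,\infty)$.

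For $t$ in a bounded range we may use $J$ itself as the cover. If $v$ or $w$ is a single letter, then $R\le e^{2\kappa}$. So assume $|v|,|w|\ge2$ and $t\ge10$.

Fix a real orthonormal basis $e_1,e_2$. Consider the two columns $c=M_ve_j$ and the two rows $r=e_i^{\mathsf T}M_w$. One column has norm at least $\|M_v\|/\sqrt2$, and one row has norm at least $\|M_w\|/\sqrt2$. Also $|rc|\le\|M_{vw}\|$. Hence $R>t$ implies
$$\frac{\|r\|\,\|c\|}{|rc|}>\frac t2 \tag{4}$$
for one of the four pairs $(r,c)$. It suffices to cover the set (4) for each pair.

*Schrödinger setting.* Use the standard basis. Since $M_ae_2=-e_1$ and $e_2^{\mathsf T}M_a=e_1^{\mathsf T}$, we have, up to sign, $c=M_{v'}e_1$ and $r=e_1^{\mathsf T}M_{w'}$. Here $v'$ is $v$, possibly without its first letter, and $w'$ is $w$, possibly without its last letter.

Put $m=|v'|$ and $N=|v'w'|$. Let $H$ be the $N\times N$ tridiagonal matrix with diagonal $v'w'$ and off-diagonal entries $1$. Let $P_{[i,j]}$ be the determinant of $x-H$ restricted to $[i,j]$, with value $1$ for an empty interval. Then
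$$c=(P_{[1,m]},P_{[1,m-1]})^{\mathsf T},\qquad r=(P_{[m+1,N]},-P_{[m+2,N]}),\qquad rc=P_{[1,N]}.$$
Cover the $N$ eigenvalues of $H$ by one-point intervals. For other $x$, let $G=(x-H)^{-1}$. Cramer's rule gives $G_{ij}=P_{[1,i-1]}P_{[j+1,N]}/P_{[1,N]}$ for $i\le j$. The four numbers $r_ic_j/(rc)$ are therefore
$$1+G_{m,m+1},\qquad G_{m,m},\qquad -G_{m+1,m+1},\qquad -G_{m,m+1}.$$
By polarization,
$$\frac{\|r\|\,\|c\|}{|rc|}\le1+\sum_\phi|\langle\phi,G\phi\rangle|,$$
where $\phi$ runs over the four unit vectors $\delta_m$, $\delta_{m+1}$ and $(\delta_m\pm\delta_{m+1})/\sqrt2$. So (4) forces $|\langle\phi,G\phi\rangle|>t/10$ for some $\phi$.

Each function $\langle\phi,G\phi\rangle$ has the form $F(x)=\sum_{k=1}^Nb_k/(x-x_k)$, with $x_k$ real, $b_k\ge0$ and $\sum b_k=1$. Boole's classical identity says that $\{|F|>\tau\}$ consists of at most $2N$ intervals, of total length $2/\tau$. This gives the required cover.

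*CMV setting.* Use the basis $(1,\pm1)/\sqrt2$. The ratios $\zeta=c_1/c_2$ and $\xi=r_1/r_2$ are obtained from the constants $\pm1$ by the recursions
$$\zeta\mapsto\frac{x\zeta-\bar a}{1-ax\zeta},\qquad \xi\mapsto x\,\frac{\xi-a}{1-\bar a\xi}.$$
Thus $B=\xi\zeta$ is a Blaschke product in $x$ of degree $|vw|$, with $B(0)=0$. On the unit circle, $\|r\|\|c\|/|rc|=2/|1+B|$. So (4) says that $B(x)$ lies in a fixed arc of length at most $4\pi/t$.

The map $B$ is a covering of the circle of degree $|vw|$. It preserves Lebesgue measure, because $B^k$ has mean $B(0)^k=0$ for every $k\ge1$. The preimage of the arc therefore consists of $|vw|$ arcs of total length at most $4\pi/t$. ∎

For $N\ge\ell\ge1$ and $q=\lfloor N/\ell\rfloor$, define
$$\mu_{\omega,N}=\frac1N\sum_{i=0}^{N-1}\delta_{T^i\omega},\qquad D_{\ell,N}(\omega,x)=\sum_{i=0}^{q-1}g_\ell(T^{i\ell}\omega,x)-g_{q\ell}(\omega,x).$$
Merge the $q$ blocks of length $\ell$ into one, two neighbours at a time, in any order. By telescoping, $D_{\ell,N}$ is the sum of $\log R$ over these $q-1$ merges. In particular, (3) gives
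$$D_{\ell,N}\ge0,\qquad\int_JD_{\ell,N}(\omega,x)\,dx\le CN/\ell. \tag{5}$$

**Lemma 3 (averaging).** For all $\omega$ and $x$,
$$\frac{g_N(\omega,x)}N\ge\frac1\ell\int g_\ell(\cdot,x)\,d\mu_{\omega,N}-\frac1{N\ell}\sum_{i=0}^{\ell-1}D_{\ell,N}(T^i\omega,x)-\frac{3\kappa\ell}N.$$

*Proof.* For $0\le i<\ell$, the words defining $g_N(\omega)$ and $g_{q\ell}(T^i\omega)$ differ by at most $2\ell$ end letters. So $g_N(\omega)\ge g_{q\ell}(T^i\omega)-2\kappa\ell$. Averaging over $i$ gives
$$g_N(\omega)\ge\frac1\ell\sum_{i=0}^{q\ell-1}g_\ell(T^i\omega)-\frac1\ell\sum_{i=0}^{\ell-1}D_{\ell,N}(T^i\omega)-2\kappa\ell.$$
Since $g_\ell\le\kappa\ell$, extending the first sum to all $i<N$ increases the right side by at most $\kappa\ell$. Divide by $N$. ∎

## 4. Proof of Theorem A

**Step 1: the exceptional set.** Fix $s\in(0,1]$ and put
$$t_k=\bigl(4^kp(2^{k+1})\bigr)^{1/s}.$$
Since $p$ is nondecreasing, (1) implies $\sum_k2^{-k}\log p(2^k)<\infty$. Hence
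$$\varepsilon_j:=\sum_{k\ge j}2^{-k-1}\log t_k\longrightarrow0. \tag{6}$$

Let $X_k$ be the set of $x\in J$ such that $R(v,w;x)>t_k$ for some $vw\in L_{2^{k+1}}$ with $|v|=|w|=2^k$. By Lemma 2, $X_k$ is covered by at most $C2^{k+1}p(2^{k+1})$ intervals, each of length at most $C/t_k$. The $s$-th powers of these lengths sum to at most $2C^{1+s}2^{-k}$. Therefore $X=\limsup_kX_k$ has zero $s$-dimensional Hausdorff measure.

We now show that $\Sigma\setminus X\subset Z$. Fix $x\in\Sigma\setminus X$, and choose $k_0$ with $x\notin X_k$ for all $k\ge k_0$.

**Step 2: words with slow growth.** For $k\ge k_0$, apply Lemma 1 with $W=L_{2^k}$. It gives a word in $L_{2^k}$ whose transfer matrix has norm at most $4t_k$. Choose $\omega^{(k)}\in\Omega$ carrying this word on $[1,2^k]$. By (6),
$$2^{-k}g_{2^k}(\omega^{(k)},x)\longrightarrow0. \tag{7}$$
Along a subsequence, $\mu_{\omega^{(k)},2^k}$ converges weakly to an invariant measure $\mu$ on $\Omega$.

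**Step 3: the exponent of $\mu$ vanishes.** Let $\ell=2^j$ and $N=2^k$, where $k>j\ge k_0$. Compute $D_{\ell,N}$ by merging blocks dyadically. For each $j\le i<k$ there are $N/2^{i+1}$ merges of blocks of length $2^i$. Each contributes at most $\log t_i$, because $x\notin X_i$. Thus
$$D_{\ell,N}(\omega,x)\le N\varepsilon_j\qquad\text{for every }\omega\in\Omega.$$
Apply Lemma 3 to $\omega^{(k)}$, and let $k\to\infty$ along the subsequence with $j$ fixed. Since $g_\ell$ is continuous, (7) gives
$$0\ge\frac1\ell\int g_\ell(\cdot,x)\,d\mu-\varepsilon_j\ge\gamma_\mu(x)-\varepsilon_j.$$
Letting $j\to\infty$ yields $\gamma_\mu(x)=0$. Some ergodic component of $\mu$ then has zero exponent at $x$, so $x\in Z$.

**Step 4: conclusion.** The set $\Sigma\setminus Z$ has zero $s$-dimensional measure for every $s\in(0,1]$, so it has dimension zero. Under the additional hypotheses, (F2) shows that $Z$ is a countable union of null sets. Hence $|\Sigma|=0$. ∎

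## 5. Proof of Theorem B

Let $\Omega$ be the closure of the set of all sequences $(f(S^n\theta))_{n\in\mathbb Z}$, $\theta\in\mathbb T^d$. Taking the closure adds no finite words. We check the hypotheses of Theorem A using two classical results.

* A minimal unipotent affine map of a torus is uniquely ergodic, with Haar measure as its invariant measure [P].
* For fixed $d$ and a fixed degree bound, $N$ real polynomials on $\mathbb R^d$ realize $O(N^d)$ sign vectors in $\{-,0,+\}^N$ [PR].

**Unique ergodicity.** Semialgebraic sets have null boundary. So for each word $w$, the set of $\theta$ whose coding begins with $w$ has null boundary. Its indicator lies between continuous functions whose integrals are arbitrarily close. By unique ergodicity of $S$, its Birkhoff averages converge uniformly in $\theta$. Thus every word has a uniform frequency in $\Omega$. The only invariant measure on $\Omega$ is therefore the image $\mu$ of Haar measure.

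**No periodic points.** A periodic orbit in $\Omega$ would have to carry $\mu$. Then $f\circ S^q=f$ almost everywhere, for some $q\ge1$. Since the torus is connected, $S^q$ is minimal. It is also unipotent affine, hence ergodic. So $f$ would be almost everywhere constant, contrary to assumption.

**Complexity.** Choose a finite list of polynomials whose signs determine membership in $[0,1)^d$ and in each level set of $f$. Lift $S^j$ to $\theta\mapsto\Lambda^j\theta+\alpha_j$. Unipotence gives $\|\Lambda^j\|=O(n^{d-1})$ for $1\le j\le n$. So, as $\theta$ ranges over $[0,1)^d$, the integer part $m$ of $\Lambda^j\theta+\alpha_j$ takes $O(n^{d(d-1)})$ values for each $j$.

The word $f(S\theta)\cdots f(S^n\theta)$ is determined by the signs of the polynomials $Q(\Lambda^j\theta+\alpha_j-m)$, with $Q$ in the list and $j,m$ as above. There are $O(n^{d^2})$ of these, all of bounded degree. Hence $p(n)=O(n^{d^3})$, and (1) holds. Theorem A now applies. ∎

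## 6. Proof of Theorem C

**Claim.** If $\Omega$ has no periodic point, then for every $t\ge1$,
$$\max_{w\in L_n}\bigl|\{x\in J:\|M_w(x)\|\le t\}\bigr|\longrightarrow0\qquad(n\to\infty).$$

Take any words $w^{(k)}=\omega^{(k)}_1\cdots\omega^{(k)}_{N_k}$, with $\omega^{(k)}\in\Omega$ and $N_k\to\infty$. It suffices to prove convergence to zero along a subsequence, so we may assume $\mu_{\omega^{(k)},N_k}\to\mu$. By (F2), the ergodic decomposition and Fubini's theorem, $\gamma_\mu>0$ almost everywhere.

Fix $\ell$. The first term on the right in Lemma 3 is bounded by $\kappa$, and converges pointwise in $x$ to $\ell^{-1}\int g_\ell\,d\mu\ge\gamma_\mu$. So (5) and bounded convergence give
$$\limsup_k\int_J\Bigl(\gamma_\mu(x)-\frac1{N_k}\log\|M_{w^{(k)}}(x)\|\Bigr)_+dx\le\frac C\ell .$$
As $\ell$ is arbitrary, these integrals tend to zero.

Let $\delta>0$. For large $k$, the integrand exceeds $\delta$ wherever $\|M_{w^{(k)}}\|\le t$ and $\gamma_\mu>2\delta$. Hence
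$$\limsup_k\bigl|\{\|M_{w^{(k)}}\|\le t\}\bigr|\le|\{\gamma_\mu\le2\delta\}|.$$
Letting $\delta\to0$ proves the claim.

Now let $W$ tile $\Omega$, with $\#W\le K$. Lemma 1 gives
$$\Sigma\subset\bigcup_{w\in W}\{\|M_w\|\le4t\}\ \cup\bigcup_{v,w\in W}\{R(v,w;\cdot)>t\}.$$
Keep $K$ and $t$ fixed, and let the shortest length in $W$ tend to infinity. The claim and Lemma 2 give $|\Sigma|\le CK^2/t$. Letting $t\to\infty$ gives $|\Sigma|=0$.

For the last assertion we use a theorem of Donoso, Durand, Maass and Petite [DDMP]: an infinite minimal subshift with $\liminf p(n)/n<\infty$ has finite topological rank. Thus it has nested Kakutani–Rokhlin partitions that generate the topology, with a bounded number of towers whose heights tend to infinity. Once a partition determines $\omega_0$, each tower spells a single word, and these words tile $\Omega$. So $\Omega$ has finite rank. ∎

## 7. Proof of Theorem D

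For a word $w$, let $\sigma(w)=\{x\in\mathbb R:|\operatorname{tr}M_w(x)|\le2\}$. We construct finite sets of words $W_l$, and put $\Sigma_l=\bigcup_{w\in W_l}\sigma(w)$.

Start with $W_0=\{a,b\}$, so that $|\Sigma_0|>4$. Choose $\eta_l>0$ with $\sum_l\eta_l<|\Sigma_0|-4$. Given $W_l$, let $u_l$ be a concatenation of all the words $vv'$ with $v,v'\in W_l$, each pair used once. Set
$$W_{l+1}=\{u_lw^{m_l+i}:w\in W_l,\ 1\le i\le N_l\}.$$
We choose $N_l$ first and $m_l$ afterwards. This order is what controls the complexity.

**Choice of $N_l$.** Let $w\in W_l$. The trace of $M_w$ is a nonconstant polynomial. So for all but countably many $x\in\sigma(w)$, the matrix $M_w(x)$ is conjugate over $\mathbb R$ to a rotation by an angle $\vartheta\notin\pi\mathbb Q$. Then
$$\operatorname{tr}M_{u_lw^j}(x)=c\cos j\vartheta+c'\sin j\vartheta,$$
with real $c,c'$ independent of $j$. This has modulus less than $2$ whenever $j\vartheta$ lies in a certain nonempty open arc. Such $j$ occur with bounded gaps.

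It follows that the closed sets
$$F_N=\Sigma_l\cap\bigcap_{m\ge1}\ \bigcup_{w\in W_l}\bigcup_{i=1}^N\sigma(u_lw^{m+i})$$
increase to $\Sigma_l$ minus a countable set. Choose $N_l$ with $|\Sigma_l\setminus F_{N_l}|<\eta_l$. Then, whatever $m_l$ is,
$$|\Sigma_l\setminus\Sigma_{l+1}|<\eta_l. \tag{8}$$

**Choice of $m_l$.** There is a constant $C_l$, independent of $m_l$, such that $\#W_{l+1}\le C_l$ and $|u_{l+1}|\le C_lm_l$. With $m_{-1}=1$, choose $m_l>m_{l-1}$ so that
$$\varphi(n)\ge C_l^2(1+3C_l)\qquad\text{for all }n\ge m_l.$$

Let $\Omega$ consist of the sequences that, for every $l$, are concatenations of words of $W_l$. It is a decreasing intersection of nonempty subshifts, hence a nonempty subshift.

**Minimality.** The shortest length in $W_l$ tends to infinity. So every word occurring in $\Omega$ lies in some $vv'$ with $v,v'\in W_l$, for large $l$. It then lies in $u_l$, and hence in every word of $W_{l+1}$. It therefore occurs with bounded gaps in every element of $\Omega$.

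**Complexity.** Let $m_l\le n<m_{l+1}$. Decomposing into words of $W_{l+2}$ shows that every word in $L_n$ occurs in a sequence
$$\cdots www\,u_{l+1}\,w'w'w'\cdots,\qquad w,w'\in W_{l+1}.$$
Each such sequence has at most $|w|+|w'|+|u_{l+1}|+n\le(1+3C_l)n$ subwords of length $n$. Hence $p(n)\le C_l^2(1+3C_l)n\le n\varphi(n)$.

**Spectrum.** Let $x\in\bigcap_l\Sigma_l$ and $\omega\in\Omega$. For each $l$, choose $w\in W_l$ with $x\in\sigma(w)$. The periodic potential $\cdots www\cdots$ has a nonzero Floquet solution $\psi$ at energy $x$, and $|\psi|$ has period $|w|$.

The word $w^{m_l}$ occurs in $u_{l+1}$, hence in $\omega$. Let $\tilde\psi$ equal $\psi$ on one such occurrence and zero elsewhere. Then
$$\|\tilde\psi\|^2\ge m_l\|\psi\|_\infty^2,\qquad\|(H_\omega-x)\tilde\psi\|^2\le4\|\psi\|_\infty^2.$$
Thus $\operatorname{dist}(x,\sigma(H_\omega))\le2/\sqrt{m_l}$ for all $l$, and so $x\in\Sigma$. By (8),
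$$|\Sigma|\ge|\Sigma_0|-\sum_l\eta_l>4.$$
The spectrum of a periodic discrete Schrödinger operator has measure at most $4$ [DS]. Hence $\Omega$ is aperiodic. ∎

**What is not claimed.** I do not know whether (1) can be weakened for strictly ergodic subshifts. Theorem D is proved only in the Schrödinger setting.
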